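\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{notation}[theorem]{Notation}

\newenvironment{PROOF}[1]
 {\begin{proof}\renewcommand{\qedsymbol}{$\square_{\text{#1}}$}}
 {\end{proof}}

\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\cb}{cb}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\comp}{comp}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\gC}{\mathfrak C}
\newcommand{\cW}{\mathcal W}
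\newcommand{\bc}{\mathbf c}
\newcommand{\bm}{\mathbf m}
\newcommand{\rest}{{\restriction}}
\newcommand{\nm}[1]{\ulcorner #1\urcorner}

\title{Existence and the number of models over a rosy predicate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be a countable complete theory and $P$ a stably embedded predicate.
Shelah and Usvyatsov conjectured that if some model of the theory of $P$ is not
the $P$-part of a model of $T$, then $T$ has many models over $P$ in all large
cardinalities. We prove this in ZFC whenever the structure induced on $P$ is
rosy, in particular when it is stable, simple or o-minimal. Nothing is assumed
about $T$ outside $P$. The number of models obtained is the largest possible:
$2^\mu$ models of power $\mu$ over a single $P$-part, for every
$\mu\ge 2^{\aleph_1}$.
\end{abstract}

\maketitle
\setcounter{section}{-1}

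\section*{Annotated Content}

\noindent\S0\quad Introduction.

\smallskip\noindent\S1\quad Preliminaries.
\begin{quote}
[In \S1A we review canonical bases over $P$, and in \S1B the consequence of
rosiness on which the paper runs (Lemma \ref{jump}). In \S1C we define trees and
escaping types, and divide the main theorem into three cases.]
\end{quote}

\noindent\S2\quad The existence property when there are no trees.
\begin{quote}
[Without trees, every set whose canonical base lies in $A$ extends to a model
with $P$-part $A$ (Theorem \ref{exist}).]
\end{quote}

\noindent\S3\quad Toward twisting an Ehrenfeucht--Mostowski model.
\begin{quote}
[An escaping type gives an indiscernible array with algebraically free entries.
An entry cannot be recovered from data on its row and data on its column (Lemma
\ref{nondeg}). So each column can be moved by automorphisms over $P$ which fix
everything generated by the other columns (Lemma \ref{step}).]
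\end{quote}

\noindent\S4\quad Many models from an escaping type.
\begin{quote}
[We insert these automorphisms at every step of a chain of length $\omega_1$. The
problem is to give all the resulting models the same $P$-part. This is done by
compactness (Claim \ref{consistent}), and yields $2^\mu$ models for every
uncountable $\mu$ (Theorem \ref{escape}).]
\end{quote}

\noindent\S5\quad Many models from a tree.
\begin{quote}
[If no type escapes, we can build models in which each element has a countable
support in $P$ (Lemma \ref{support}). Such a model contains only those trees
which were put into it, and again we get $2^\mu$ models (Theorem \ref{tree}).]
\end{quote}

\section{Introduction}

We shall prove the following, in ZFC.

\begin{theorem}\label{intro}
Let $T$ be a complete theory in a countable language, and let $P$ be a stably
embedded unary predicate whose induced theory $T^P$ is rosy. Suppose that some
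model of $T^P$ is not the $P$-part of a model of $T$. Then for every
$\mu\ge2^{\aleph_1}$ there is $A\models T^P$ of power $\mu$ which is the $P$-part
of $2^\mu$ models of $T$ of power $\mu$, no two of them isomorphic over $A$.
\end{theorem}

The theorem belongs to classification theory over a predicate, where a model is
to be described relative to its $P$-part. One says that $T$ has the
\emph{Gaifman property} if every model of $T^P$ is the $P$-part of a model of
$T$. In 1974 Gaifman \cite{Ga} asked whether this follows when every model is
determined by its $P$-part. Pillay and Shelah \cite{PS} introduced stability over
$P$, and derived many models from its failure under set-theoretic hypotheses.
Shelah \cite{Sh234} obtained the Gaifman property from categoricity over $P$
which persists in forcing extensions. Hart and Shelah \cite{HS} showed that
categoricity over $P$ can hold up to any given $\aleph_k$ and fail later. See
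\cite{Pi} for a recent account of this history.

The Gaifman property holds when $T$ is stable, by the existence of locally atomic
models \cite{La}, and when all complete sets are stable over $P$ \cite{Us}. Bays,
Kaplan and Simon have announced it for simple $T$ with $P$ stably embedded, while
Hrushovski has shown that stable embeddedness alone does not suffice (both are
reported in \cite{Pi}). Shelah and Usvyatsov then proposed the \emph{Generalized
Gaifman Conjecture} \cite[Conjecture 1.1]{SU}:
\begin{quote}
If a countable $T$ fails the Gaifman property, then for all large enough regular
$\lambda$ and all $\mu\ge\lambda$ it has $2^\lambda$ models of power $\mu$ which
are non-isomorphic over $P$.
\end{quote}
Their standing hypothesis is that $P$ is stably embedded and that $T^P$ carries
all the induced structure. They proved the Gaifman property from the stability of
certain systems of models. The non-structure half was left open, even in forcing
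extensions. Zhang \cite{Zh} showed that the conjecture is false if $T^P$ is allowed
to forget part of the induced structure. He asked whether a theory without the
Gaifman property can have a bounded number of models over $P$.

Theorem \ref{intro} proves the conjecture, under the standing hypothesis, for
every theory with a rosy predicate. It gives $2^\mu$ in place of $2^\lambda$, and
it answers Zhang's question negatively for these theories. The class includes all
cases in which $P$ is a pure algebraically closed, real closed or pseudofinite
field, or a pure divisible ordered abelian group. The restriction concerns $P$
only, and the Gaifman property can fail even when $P$ is $\omega$-stable (Example
\ref{example}). We do not settle the conjecture for predicates which are not rosy.

The plan resembles that of the proof by Kolman and Shelah \cite{KS} that categoricity
above a measurable cardinal implies amalgamation. They repeat a single defect at
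every step of a chain. They then compare the chain with an Ehrenfeucht--Mostowski
model, in which every element has finite support and which therefore has steps
where the defect cannot occur. Here the defect is an element whose relation to the
earlier part of the chain involves infinitely many new elements of $P$. There is
an additional difficulty. The models being compared must have the same $P$-part,
although by hypothesis we cannot build models over arbitrary $P$-parts. So we
generate the $P$-part together with the models, and we must ensure that the
elements of $P$ created by one model do not allow another to reconstruct the
defect.

Our debts are as follows. Altering the maps of a chain of length $\omega_1$ is
the familiar way to obtain a non-zero derived limit, as in Mitchell \cite{Mi}. The
choice of a row and a column at the end of \S4 is the Kuratowski--Sierpi\'nski
free set argument. The choice of a branch in \S5 is modelled on Shelah's treatment
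of unsuperstable theories \cite[Ch.~VIII]{Shc}. The construction in \S2 is a
variant of the locally atomic constructions of \cite{La,Us}.

Section 1 fixes the framework and states the full dichotomy. Section 2 contains
its structure side. Sections 3 and 4 prove non-structure when some type escapes,
and Section 5 treats the remaining case.

\section{Preliminaries}

Two assumptions are in force from now on. The second is not needed in \S2.

\begin{assumption}
$T$ is complete in a countable language $L$, and $P$ is an infinite, stably
embedded unary predicate. $T^P$ is the theory of $P$ with a relation for each
$\emptyset$-definable subset of a power of $P$.
\end{assumption}

\begin{assumption}
$T^P$ is rosy.
\end{assumption}

\subsection*{\S1A. Canonical bases over $P$}

\begin{notation}
(1) $\gC$ is a big model of $T$ in the sense of \cite[Ch.~10]{Ho}. Sets and models
are small. We work in $\gC^\eq$, so finite tuples are treated as elements. The
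operators $\acl$ and $\dcl$ are those of $\gC^\eq$ in the language $L^\eq$.

(2) $P^\eq$ is the union of the imaginary sorts of the structure induced on $P$.
For $A\prec P$ let $A^\eq=\dcl(A)\cap P^\eq$. This set is algebraically closed in
$P^\eq$.

(3) $\cb(X)=\dcl(X)\cap P^\eq$.

(4) A \emph{$P$-function} is a $\emptyset$-definable function $d(x,y)$ with values
in a sort of $P^\eq$. Partial functions are made total by adding a definable point
to the target sort. Thus the elements of $\cb(X\cup\{c\})$ are the values $d(c,m)$
of $P$-functions at finite tuples $m$ from $X$.
\end{notation}

\begin{fact}\label{se}
(1) Let $B\subseteq P^\eq$. A subset of a sort of $P^\eq$ which is definable over
$X\cup B$ is definable over $\cb(X)\cup B$. In particular
\[
\acl(X\cup B)\cap P^\eq\subseteq\acl(\cb(X)\cup B).
\]

(2) If an automorphism $\rho$ fixes $\cb(X)$ pointwise, then some automorphism
which fixes $P$ pointwise agrees with $\rho$ on $X$.
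\end{fact}

These are standard consequences of stable embeddedness; see \cite[Appendix]{CH}.
For (2), note that $\tp(X/\cb(X))$ implies $\tp(X/P)$. Hence $\rho\rest X$ is
elementary over $P$, and any small map which is elementary over $P$ extends to one
more point. Back-and-forth gives the required automorphism on a small model, and
bigness gives it on $\gC$.

\begin{fact}\label{neumann}
Let $e_i$ $(i<\omega)$ be finite tuples such that no coordinate of $e_i$ lies in
$\acl(B\cup e_{<i})$. For every set $Z$ there is an automorphism $\rho$ over $B$
such that no coordinate of $\rho(e_i)$ lies in $\acl(Z\cup B\cup\rho(e_{<i}))$.
\end{fact}

This follows by applying P.~M.~Neumann's separation lemma (see \cite[\S4.2]{Ho})
to the $e_i$ in turn.

\subsection*{\S1B. Rosy predicates}

For the next fact see \cite{On,Ad,EO}.

\begin{fact}\label{thorn}
Thorn-independence in $P^\eq$ is symmetric, monotone and base monotone. If $a$ is
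independent from $Q$ over $B$ and $a\in\acl(B\cup Q)$, then $a\in\acl(B)$. A finite
tuple is independent from any set over a countable subset of that set. A type which
is finitely satisfiable in a model does not thorn-fork over that model. Stable,
simple and o-minimal theories are rosy.
\end{fact}

\begin{lemma}\label{jump}
Let $\langle B_i:i<\gamma\rangle$ be an increasing sequence of subsets of $P^\eq$.
Suppose that $a_i\notin\acl(B_i)$, and that $a_i\in B_j$ whenever $i<j$. Then for
every $Q\subseteq P^\eq$, at most $|Q|+\aleph_0$ indices $i$ satisfy
$a_i\in\acl(B_i\cup Q)$.
\end{lemma}

\begin{PROOF}{\ref{jump}}
It suffices to treat finite $Q$. If the lemma fails, pass to a subsequence so that
$\gamma=\omega_1$ and $a_i\in\acl(B_i\cup Q)$ for all $i$. Now $Q$ is independent
from $\bigcup_iB_i$ over a countable subset, which lies in some $B_i$. So $Q$ is
independent from $a_i$ over $B_i$, whence $a_i\in\acl(B_i)$, a contradiction.
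\end{PROOF}

\subsection*{\S1C. Trees and escaping types}

\begin{definition}\label{patterns}
Let $d$ be a $P$-function.

(1) A \emph{$d$-tree} of height $\gamma$ and width $\kappa$ consists of elements
$m_s$ $(s\in{}^{\gamma>}\kappa)$ and $c_t$ $(t\in{}^\gamma\kappa)$ such that,
whenever $i<\gamma$ and $t\rest i=t'\rest i=s$,
\[
d(c_t,m_s)=d(c_{t'},m_s)\iff t(i)=t'(i).
\]
We call $a_{t\rest(i+1)}=d(c_t,m_{t\rest i})$ a \emph{label} at the node
$t\rest i$.

(2) $T$ \emph{has trees} if for some $d$ there are $d$-trees of width $\omega$ and
of every finite height.

(3) $T$ \emph{has an escaping type} if there are $d$, $c$ and
$\langle m_j:j<\omega\rangle$ such that for every $j$
\[
d(c,m_j)\notin\acl\bigl(\{m_l:l<\omega\}\cup\{d(c,m_l):l<j\}\bigr).
\]
\end{definition}

The full result is the following. Theorem \ref{intro} follows from it, since
clause (A) with $D=\emptyset$ is the Gaifman property.

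\begin{theorem}\label{main}
At least one of the following holds.
\begin{enumerate}[(A)]
\item Whenever $A\prec P$ and $\cb(D)\subseteq A^\eq$, there is a model
$M$ with $D\subseteq M^\eq$ and $P(M)=A$.
\item For every $\mu\ge2^{\aleph_1}$ there is $A\prec P$ of power $\mu$ which is the
$P$-part of $2^\mu$ models of power $\mu$, pairwise non-isomorphic over $A$.
\end{enumerate}
\end{theorem}

\begin{PROOF}{\ref{main}}
First, if $T$ does not have trees, then (A) holds by Theorem \ref{exist}.

Second, if $T$ has an escaping type, then (B) holds by Theorem \ref{escape}.

Third, if $T$ has trees and no escaping type, then (B) holds by Theorem \ref{tree}.
\end{PROOF}

\begin{example}\label{example}
Consider finite structures consisting of three disjoint sets $C$, $Q$, $V$, a map
$\pi\colon V\to Q$, and a colouring $f\colon[V]^2\to C$ with no monochromatic
triangle. They can be amalgamated by giving the new pairs distinct new colours. The
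class is uniformly locally finite, so the theory $T$ of its Fra\"iss\'e limit
eliminates quantifiers. Hence $P=C\cup Q$ is stably embedded, and $T^P$ is the
theory of two infinite sets. In every model $\pi$ is onto. By the Erd\H os--Rado
theorem there is no model with $|C|=\aleph_0$ and $|Q|>2^{\aleph_0}$, so $T$ fails
the Gaifman property.
\end{example}

\section{The existence property when there are no trees}

\begin{definition}
A formula $\theta(x)$ is \emph{$d$-bounded on $D$} if for every tuple $m$ from $D$
the set $\Omega(\theta,d,m)=\{d(c,m):c\models\theta\}$ is finite.
\end{definition}

\begin{lemma}\label{dense}
Suppose that $T$ does not have trees, $A\prec P$, $A^\eq\subseteq D$ and
$\cb(D)\subseteq A^\eq$. For every $P$-function $d$, every consistent formula
$\theta_0(x)$ over $D$ is implied by a consistent formula over $D$ which is
$d$-bounded on $D$.
\end{lemma}

\begin{PROOF}{\ref{dense}}
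Suppose not. We show by induction on $n$:
\begin{enumerate}
\item[$(*)_n$] for each consistent $\theta\vdash\theta_0$ over $D$ there is a
$d$-tree of height $n$ and width $\omega$ in which every $c_t$ satisfies $\theta$.
\end{enumerate}
For $n=0$ take any realization of $\theta$. For $n+1$, choose $m$ from $D$ with
$\Omega(\theta,d,m)$ infinite. By Fact \ref{se}(1) this set is definable over
$A^\eq$, so it contains distinct elements $a_k\in A^\eq$ $(k<\omega)$. Apply
$(*)_n$ to each formula $\theta(x)\wedge d(x,m)=a_k$, and join the resulting trees
at the root $m$. Thus $T$ has trees, a contradiction.
\end{PROOF}

\begin{theorem}\label{exist}
If $T$ does not have trees, then clause (A) of Theorem \ref{main} holds.
\end{theorem}

\begin{PROOF}{\ref{exist}}
By Fact \ref{se}(1) we may assume $A^\eq\subseteq D$. Let $\theta(x)$ be a
consistent formula over $D$. There are countably many $P$-functions, so by Lemma
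\ref{dense} there is $c\models\theta$ which, for each $d$, satisfies a formula over
$D$ that is $d$-bounded on $D$. Every value $d(c,m)$ with $m$ from $D$ then lies in
a finite set definable over $A^\eq$. Hence $\cb(D\cup\{c\})\subseteq A^\eq$.

Repeat this transfinitely, taking unions at limits, until the Tarski--Vaught test
is satisfied. The resulting model $M$ has $\cb(M)\subseteq A^\eq$, so $P(M)=A$.
\end{PROOF}

\section{Toward twisting an Ehrenfeucht--Mostowski model}

In this section and the next, $T$ has an escaping type, witnessed by the
$P$-function $d$.

\begin{definition}
(1) A family $\langle a_{\gamma,x}\rangle$ in $P^\eq$, indexed by a product of two
linear orders, is \emph{free} if, in one of the two lexicographic orders, no member
is algebraic over the preceding ones.

(2) Let $L_1\supseteq L^\eq$ be countable. An \emph{$L_1$-array} is an expansion of
a model of $T^\eq$ to $L_1$, together with mutually indiscernible sequences
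$\langle c_\gamma:\gamma<\omega\rangle$ and $\langle m_x:x<\omega\rangle$ from the
two argument sorts of $d$. We call the $c_\gamma$ \emph{rows} and the $m_x$
\emph{columns}. We always take the structure to be big and let it serve as $\gC$.
We write $\dcl_1$ for definable closure in $L_1$, while $\acl$ and $\cb$ still refer
to $L^\eq$.

(3) An $L_1$-definable function $w$ from the sort of the columns to itself is
\emph{admissible} if $\langle d(c_\gamma,w(m_x))\rangle_{\gamma,x}$ is free.
\end{definition}

By Ramsey's theorem and compactness, any two sequences can be replaced by mutually
indiscernible ones, preserving each formula which holds of all increasing tuples.
We call this \emph{extraction}. Freeness is expressed by such formulas, so
extraction preserves it.

\begin{lemma}\label{start}
Let $L_0$ be obtained from $L^\eq$ by adding a Skolem function $F_\psi$ for each
formula $\psi(x,\bar y)$. There is an $L_0$-array in which the identity is
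admissible.
\end{lemma}

\begin{PROOF}{\ref{start}}
Take $c$ and $\langle m_x:x<\omega\rangle$ as in Definition \ref{patterns}(3). By
Fact \ref{neumann} choose successively conjugates $c_\gamma$ of $c$ over
$\{m_x:x<\omega\}$ such that each $d(c_\gamma,m_x)$ is non-algebraic over the
entries of the earlier rows and the earlier entries of its own row. Add Skolem
functions and extract.
\end{PROOF}

\begin{lemma}\label{nondeg}
In an $L_1$-array put
\begin{align*}
U_x&=P^\eq\cap\dcl_1\bigl(\{c_\gamma:\gamma<\omega\}\cup\{m_{x'}:x'\ne x\}\bigr),\\
V_\gamma&=P^\eq\cap\dcl_1\bigl(\{c_{\gamma'}:\gamma'\ne\gamma\}\cup\{m_x:x<\omega\}\bigr).
\end{align*}
If $w$ is admissible, then $d(c_\gamma,w(m_x))\notin\acl(U_x\cup V_\gamma)$.
\end{lemma}

\begin{PROOF}{\ref{nondeg}}
Write $a_{\gamma,x}=d(c_\gamma,w(m_x))$. We use only that this is a free family
given by a definable function of $c_\gamma$ and $m_x$. So by symmetry we may assume
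that it is free in the order which compares columns first.

Suppose $a_{\gamma,x}\in\acl(p,q)$, where $p$ and $q$ are finite tuples from $U_x$
and $V_\gamma$. Stretch the array, replacing the column $x$ by $\omega_1$ columns
and the row $\gamma$ by $\omega_2$ rows. From now on $x$ and $\gamma$ range over
these new indices. Since $p$ does not involve the replaced column and $q$ does not
involve the replaced row, there are finite tuples $p_\gamma$, $q_x$ with
\[
a_{\gamma,x}\in\acl(p_\gamma,q_x)\qquad\text{for all }\gamma<\omega_2,\ x<\omega_1.
\]
Let $Q=\bigcup_xq_x$, and let $B_{\gamma,x}$ be the set of entries preceding
$a_{\gamma,x}$. By Lemma \ref{jump}, for each $x$ there are at most $\aleph_1$ rows
$\gamma$ with $a_{\gamma,x}\in\acl(B_{\gamma,x}\cup Q)$. Fix $\gamma$ for which this
happens for no $x$. Then
\[
a_{\gamma,x}\notin\acl\bigl(Q\cup\{a_{\gamma,x'}:x'<x\}\bigr)\qquad(x<\omega_1).
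\]
But all these elements are algebraic over $Q\cup p_\gamma$. As $p_\gamma$ is finite,
this contradicts Lemma \ref{jump}.
\end{PROOF}

\begin{lemma}\label{step}
Suppose we are given an $L_1$-array, a finite set $\cW$ of admissible functions,
and $N<\omega$. Let $L_2$ add to $L_1$ function symbols $\sigma_j(y,\cdot)$ $(j<N)$,
one on each sort, where $y$ is of the sort of the columns. Then there is an
$L_2$-array, whose sequences have the same $L_1$-type as the given ones, such that:
\begin{enumerate}[(a)]
\item $\sigma_j(m_x,\cdot)$ is an $L^\eq$-automorphism which fixes $P^\eq$
pointwise;
\item $\sigma_j(m_x,\cdot)$ fixes $\dcl_1\{m_{x'}:x'\ne x\}$ pointwise;
\item for $w\in\cW$ and $j<N$, the function $y\mapsto\sigma_j(y,w(y))$ is
admissible;
\item for $w\in\cW$ and all $\gamma,x$, the values
$d\bigl(c_\gamma,\sigma_j(m_x,w(m_x))\bigr)$, $j<N$, are distinct.
\end{enumerate}
\end{lemma}

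\begin{PROOF}{\ref{step}}
Let $C$ be the set of rows, $G=\dcl_1\{m_x:x<\omega\}$ and
$H_x=\dcl_1\{m_{x'}:x'\ne x\}$. We choose automorphisms $\sigma_{x,j}$ by induction
on $(x,j)$ in the lexicographic order. At the stage $(x,j)$, let $Z$ be the set of
all values $d(c_\gamma,\sigma_{x',j'}(w(m_{x'})))$ obtained at earlier stages, and
put
\[
B=\cb(C\cup H_x)\cup\cb(G),\qquad e_\gamma=\langle d(c_\gamma,w(m_x)):w\in\cW\rangle.
\]
For every $\gamma$ we have $\cb(C\cup H_x)\subseteq U_x$ and
$\cb(G)\cup e_{<\gamma}\subseteq V_\gamma$. So by Lemma \ref{nondeg} no coordinate of
$e_\gamma$ is algebraic over $B\cup e_{<\gamma}$. By Fact \ref{neumann} there is an
$L^\eq$-automorphism $\rho$ over $B$ such that:
\begin{enumerate}
\item[$(*)$] no coordinate of $\rho(e_\gamma)$ lies in
$\acl(Z\cup\rho(e_{<\gamma}))$.
\end{enumerate}
By Fact \ref{se}(2) there are automorphisms $\pi,\pi'$ over $P$ such that $\pi$
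agrees with $\rho$ on $C\cup H_x$, and $\pi'$ agrees with $\rho$ on $G$. Let
$\sigma_{x,j}=\pi^{-1}\pi'$. It fixes $P^\eq\cup H_x$ pointwise, and
\[
d\bigl(c_\gamma,\sigma_{x,j}(w(m_x))\bigr)
=d\bigl(\pi(c_\gamma),\pi'(w(m_x))\bigr)
=\rho\bigl(d(c_\gamma,w(m_x))\bigr).
\]
Interpret $\sigma_j(m_x,\cdot)$ as $\sigma_{x,j}$, and $\sigma_j(y,\cdot)$ as the
identity for other $y$. Then (a) and (b) hold. By $(*)$, so do (d) and the freeness
required in (c). Finally extract. This preserves all four clauses.
\end{PROOF}

\section{Many models from an escaping type}

\begin{theorem}\label{escape}
Suppose that $T$ has an escaping type and $\mu\ge\aleph_1$. Then there are
$A\models T^P$ of power $\mu$ and models $W_S$ $(S\subseteq\mu)$ of power $\mu$ with
$P$-part $A$, pairwise non-isomorphic over $A$.
\end{theorem}

The model $W_S$ will be generated by rows $\bc_\delta$, by columns $\bm_{\alpha,n}$
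with $\alpha\in S$, and by all the elements of $P$ which occur in any of the models.
We first describe the generation syntactically.

\begin{definition}
(1) We define (sorted) \emph{terms} by recursion:
\begin{enumerate}[(a)]
\item the symbols $\bc_\delta$ $(\delta<\omega_1)$ and $\bm_{\alpha,n}$
$(\alpha<\mu$, $n<\omega)$ are terms;
\item if $\bar\tau$ is a tuple of terms of the appropriate sorts, then
$F_\psi(\bar\tau)$ is a term;
\item if $u\subseteq\comp(\tau)$ and $\tau$ is a $u$-term whose sort belongs to
$P^\eq$, then $\nm{\tau,u}$ is a term of that sort, called a \emph{name}.
\end{enumerate}
Here $\row(\tau)$ is the set of $\delta$ such that $\bc_\delta$ occurs in $\tau$, and
$\col(\tau)$ is the set of $(\alpha,n)$ such that $\bm_{\alpha,n}$ occurs in $\tau$.
Occurrences inside names are counted. The set $\comp(\tau)$ is the projection of
$\col(\tau)$ to $\mu$. For $S\subseteq\mu$, a term is an \emph{$S$-term} if every
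$\bm_{\alpha,n}$ which occurs in it outside all names has $\alpha\in S$. In
particular, a name is an $S$-term for every $S$.

(2) Take a new constant $[\tau,u]$ for each $u\subseteq\comp(\tau)$ such that $\tau$
is a $u$-term. For an $S$-term $\tau$ write $\tau^S=[\tau,S\cap\comp(\tau)]$. There
are $\mu$ constants.

(3) $\Gamma$ consists of $T^\eq$ and the following sentences, for all
$S,S'\subseteq\mu$:
\begin{enumerate}
\item[$(\Gamma1)$] $(\exists x)\psi(x,\bar\tau^S)\to
\psi(F_\psi(\bar\tau)^S,\bar\tau^S)$, for $S$-terms $\bar\tau$;
\item[$(\Gamma2)$] $\nm{\tau,u}^S=[\tau,u]$;
\item[$(\Gamma3)$] $d(\bc_\delta^{S'},\bm_{\alpha,n}^{S'})\ne d(y^S,z^S)$, whenever
$\alpha\in S'\setminus S$, and $y,z$ are $S$-terms with $(\alpha,n)\notin\col(y)$ and
$\row(z)\subseteq\delta$.
\end{enumerate}
\end{definition}

\begin{claim}\label{consistent}
$\Gamma$ is consistent.
\end{claim}

\begin{PROOF}{\ref{consistent}}
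Fix a finite part of $\Gamma$. Let $\delta_1<\dots<\delta_l$ and $x_1,\dots,x_k$ list
the indices of the rows and columns which occur in it, where $x_i=(\alpha_i,n_i)$.
We consider only terms built from these. Let $N$ exceed the number of instances of
$(\Gamma3)$ in the finite part.

\smallskip
\underline{Stage A: the automorphisms.} Start with the array of Lemma \ref{start} and
$\cW=\{\mathrm{id}\}$. For $r=1,\dots,l$ in turn, do the following.

First apply Lemma \ref{step} $k$ times, obtaining symbols $\sigma^{r,i}_j$ $(j<N)$ at
the $i$-th application. After each application, add to $\cW$ the admissible functions
supplied by clause (c). Then add a constant $c^r$ for the first row, and delete that
row from the sequence. What remains is an array for the enlarged language, in which
the members of $\cW$ are still admissible.

Later applications of the lemma preserve the type of the columns in the earlier
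languages. So in the final array, clauses (a) and (b) hold for each $\sigma^{r,i}_j$,
with $\dcl_1$ computed in the language available just before this symbol was added.
Clause (d) holds for $\sigma^{r,i}_j$ with $c^r$ in place of $c_\gamma$. Fix distinct
columns $m_1,\dots,m_k$ of the final array.

\smallskip
\underline{Stage B: the twisted chains.} Let $\eta$ be a function from
$\{1,\dots,l\}\times\{1,\dots,k\}$ to $N$. For $S\subseteq\mu$, let $g^S_r$ be the
composite of the automorphisms
\[
\sigma^{r,i}_{\eta(r,i)}(m_i,\cdot),\qquad\alpha_i\in S,
\]
applied in increasing order of $i$. The \emph{level} $\ell(\tau)$ of a term is the
largest $r$ with $\delta_r\in\row(\tau)$, or $0$ if there is none. We define
$v^S_r(\tau)$ for $\ell(\tau)\le r\le l$, by induction on $\tau$ and then on $r$. For
$r=\ell(\tau)$ put
\begin{align*}
v^S_r(\bc_{\delta_r})&=c^r,&
v^S_r(F_\psi(\bar\tau))&=F_\psi(v^S_r(\bar\tau)),\\
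v^S_0(\bm_{x_i})&=m_i,&
v^S_r(\nm{\tau',u})&=v^u_r(\tau').
\end{align*}
For $r>\ell(\tau)$ put $v^S_r(\tau)=g^S_r(v^S_{r-1}(\tau))$. The $g_r^S$ fix $P^\eq$,
so the value of a term whose sort belongs to $P^\eq$ does not change after its own
level.

\begin{enumerate}
\item[$\boxplus$] If $x_i\notin\col(\tau)$, then $v^S_r(\tau)$ depends neither on the
numbers $\eta(r',i)$, $r'\le l$, nor on whether the factors with index $i$ are present
in the maps $g^S_{r'}$.
\end{enumerate}

[Why? Follow the computation in the order in which the symbols were added in Stage A.
By induction, the current value of $\tau$ is always definable from
$\{m_{i'}:x_{i'}\in\col(\tau)\}$ in the language added so far. Indeed, the next factor
$\sigma^{r',i'}_j(m_{i'},\cdot)$ fixes this value if $x_{i'}\notin\col(\tau)$, by clause
(b). Otherwise it uses only a parameter which is already allowed. The clauses for
$r=\ell(\tau)$ introduce no further columns, and $c^r$ is used only after it has been
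added to the language. So every factor with index $i$ acts trivially on $\tau$ and on
all its subterms, including those inside names.]

In particular $v^S_l(\tau)$ depends on $S$ only through $S\cap\comp(\tau)$. Interpret
$[\tau,u]$ as $v^u_l(\tau)$, so that $\tau^S$ is interpreted as $v^S_l(\tau)$.

For every $\eta$ this satisfies $(\Gamma1)$. The required implication holds at the
level of $F_\psi(\bar\tau)$, and the later maps $g^S_r$ are automorphisms which are
applied to $F_\psi(\bar\tau)$ and $\bar\tau$ alike. It also satisfies $(\Gamma2)$, since
these maps fix $P^\eq$.

\smallskip
\underline{Stage C: the choice of $\eta$.} Consider an instance of $(\Gamma3)$, with
$\delta=\delta_r$ and $(\alpha,n)=x_i$. Let $\eta(r,i)$ vary, and keep the other values
of $\eta$ fixed.

The right side is constant. For $y^S$ this holds by $\boxplus$. As for $z$, every name
occurring in it has level below $r$, so its value does not involve $\eta(r,i)$. Also
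$\alpha_i\notin S$, so none of the maps $g^S_{r'}$ involves $\eta(r,i)$. Hence $z^S$ is
constant too.

The left side takes $N$ distinct values. The maps $g^{S'}_{r'}$ with $r'>r$ fix
$P^\eq$, so it equals $d(c^r,v^{S'}_r(\bm_{x_i}))$. By $\boxplus$, only the factors with
index $i$ move $\bm_{x_i}$. So it equals
\[
d\bigl(c^r,\sigma^{r,i}_{\eta(r,i)}(m_i,w(m_i))\bigr),
\]
where $w$ is composed from the $\sigma^{r',i}_{\eta(r',i)}$ with $r'<r$. This $w$ belonged
to $\cW$ when $\sigma^{r,i}_j$ was added, so clause (d) applies.

Thus each instance of $(\Gamma3)$ fails for at most the fraction $1/N$ of all $\eta$.
There are fewer than $N$ instances, so some $\eta$ satisfies them all.
\end{PROOF}

\begin{proof}[Proof of Theorem \ref{escape}]
\renewcommand{\qedsymbol}{$\square_{\text{\ref{escape}}}$}
In a model of $\Gamma$ consider the set $\{\tau^S:\tau\text{ an $S$-term}\}$. By
$(\Gamma1)$ it is an elementary submodel, so it has the form $W_S^\eq$ with
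$W_S\models T$. By $(\Gamma2)$ its intersection with $P^\eq$ consists of all the
$[\tau,u]$ whose sort belongs to $P^\eq$. This does not depend on $S$, so the $W_S$ have
a common $P$-part $A$. By $(\Gamma3)$ the elements
$d(\bc_0^{\{\alpha\}},\bm_{\alpha,0}^{\{\alpha\}})$, $\alpha<\mu$, of $A^\eq$ are distinct.
Hence $A$ and all the $W_S$ have power $\mu$.

Suppose that $\alpha\in S'\setminus S$ and that $f\colon W_{S'}\to W_S$ is an isomorphism
over $A$. Extend $f$ to imaginaries; it fixes $A^\eq$. For $n<\omega$ choose an $S$-term
$z_n$ with $f(\bm_{\alpha,n}^{S'})=z_n^S$. Choose $\delta<\omega_1$ with
$\row(z_n)\subseteq\delta$ for all $n$. Next choose an $S$-term $y$ with
$f(\bc_\delta^{S'})=y^S$, and finally $n$ with $(\alpha,n)\notin\col(y)$. Then
\[
d(y^S,z_n^S)=f\bigl(d(\bc_\delta^{S'},\bm_{\alpha,n}^{S'})\bigr)
=d(\bc_\delta^{S'},\bm_{\alpha,n}^{S'}),
\]
contrary to $(\Gamma3)$.
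\end{proof}

\section{Many models from a tree}

It remains to treat theories which have trees but no escaping type. We first place
many trees in general position, as successive coheirs over a countable model.

\begin{lemma}\label{copies}
Suppose that $T$ has trees, witnessed by $d$, and let $\mu$ be a cardinal. There are
$d$-trees $X_\alpha$ $(\alpha<\mu)$ of height and width $\omega_1$ with the following
property. For every $\alpha$, every node $s$ and every countable $b\subseteq P^\eq$, some
label of $X_\alpha$ at $s$ lies outside
\[
\acl\Bigl(\cb\bigl(\textstyle\bigcup_{\beta\ne\alpha}X_\beta\bigr)\cup b\Bigr).
\]
\end{lemma}

\begin{PROOF}{\ref{copies}}
A finite part of the description of a $d$-tree of height and width $\omega_1$ mentions
finitely many branches and levels. Add the levels at which these branches split, and
restrict the branches to the resulting finite set of levels. This shows that the finite
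part is realized in a $d$-tree of finite height. So by compactness there is a $d$-tree
$X$ of height and width $\omega_1$.

Fix a countable model $M$. Choose conjugates $X_\alpha$ of $X$ over $M$ such that
$\tp(X_\alpha/M\cup X_{<\alpha})$ is finitely satisfiable in $M$. Then so is
$\tp(X_{>\alpha}/M\cup X_{\le\alpha})$.

Fix $\alpha$ and $s$. The labels of $X_\alpha$ at $s$ are uncountably many distinct
elements. So among them we can choose $a_\xi$ $(\xi<\omega_1)$ with
$a_\xi\notin\acl(M\cup a_{<\xi})$. We claim:
\begin{enumerate}
\item[$(*)$] $a_\xi\notin\acl(M\cup X_{<\alpha}\cup X_{>\alpha}\cup a_{<\xi})$.
\end{enumerate}

[Why? Suppose otherwise. By finite satisfiability, the parameters from $X_{>\alpha}$ in
an algebraic formula for $a_\xi$ can be replaced by parameters from $M$. So
$a_\xi\in\acl(Z\cup a_{<\xi})$, where $Z=\cb(M\cup X_{<\alpha})$. The type of $a_{\le\xi}$
over $Z$ is finitely satisfiable in $P(M)^\eq$. By Fact \ref{thorn}, $a_\xi$ is then
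independent from $Z$ over $P(M)\cup a_{<\xi}$. Hence $a_\xi\in\acl(P(M)\cup a_{<\xi})$,
contrary to its choice.]

Now apply Lemma \ref{jump} with $B_\xi=\cb(\bigcup_{\beta\ne\alpha}X_\beta)\cup a_{<\xi}$
and $Q=b$.
\end{PROOF}

\begin{lemma}\label{support}
Suppose that $T$ has no escaping type, $\mu$ is infinite and $|X|\le\mu$. There is
$A\prec P$ of power $\mu$ with the following property. For every $Y\subseteq X$ there are
a model $W$ of power $\mu$, with $Y\subseteq W^\eq$ and $P(W)=A$, and countable sets
$b(y)\subseteq A^\eq$ $(y\in W^\eq)$, such that for all $y,z\in W^\eq$
\[
\cb(Y\cup\{y,z\})\subseteq\acl\bigl(\cb(Y)\cup b(y)\cup b(z)\bigr).
\]
\end{lemma}

\begin{PROOF}{\ref{support}}
Let $\zeta$ be the ordinal $\mu\cdot\omega$. Choose a continuous chain
$\langle A_i:i<\zeta\rangle$ of elementary submodels of $P$ of power $\mu$, with
$\cb(X)\subseteq A_0^\eq$, such that:
\begin{enumerate}
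\item[$(*)_1$] if $\Omega\subseteq P^\eq$ is infinite and definable over $A_{i+1}^\eq$, and
$F\subseteq A_{i+1}^\eq$ is finite, then $\Omega\cap A_{i+1}^\eq\not\subseteq\acl(A_i\cup F)$.
\end{enumerate}
Each $A_{i+1}$ is obtained by closing off in $\omega$ steps. Let $A=\bigcup_iA_i$.

Given $Y$, we choose elements $y_i$ $(i<\zeta)$ so that the sets
\[
D_i=Y\cup A_i^\eq\cup\{y_j:j<i\}
\]
satisfy $\cb(D_i)\subseteq A_i^\eq$. At step $i$ we are given a consistent formula
$\theta(x)$ over $D_i$, which $y_i$ must satisfy. We arrange that every consistent formula
over $D_{\mu\cdot n}$ is dealt with during the next $\mu$ steps.

At step $i$, go through the $P$-functions $d$ in a list of type $\omega$, strengthening
$\theta$ as follows. As long as the current $\theta$ is not $d$-bounded on $D_i$, choose $m$
from $D_i$ with $\Omega(\theta,d,m)$ infinite. By Fact \ref{se}(1) this set is definable
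over $A_{i+1}^\eq$. By $(*)_1$ it contains some $a\in A_{i+1}^\eq$ which is not algebraic
over $A_i$ together with the values chosen earlier in this step. Replace $\theta$ by
$\theta\wedge d(x,m)=a$.

For each $d$ this stops after finitely many repetitions.

[Why? Otherwise we obtain $m_j$ and $a_j$ $(j<\omega)$, and by compactness some $c$ with
$d(c,m_j)=a_j$ for all $j$. We have $a_j\notin\acl(A_i\cup a_{<j})$, and
$\cb(\{m_l:l<\omega\})\subseteq A_i^\eq$. By Fact \ref{se}(1) this is an escaping type.]

Let $y_i$ realize all the formulas obtained. Let $E_i\subseteq D_i$ be the countable set of
parameters from $D_i$ which were used, and $b_i\subseteq A_{i+1}^\eq$ the countable set of
values $a$ which were chosen. For $m$ from $D_i$, each $d(y_i,m)$ lies in a finite set
definable over $E_i\cup m\cup b_i$. So by Fact \ref{se}(1):
\begin{enumerate}
\item[$(*)_2$] if $E_i\subseteq D\subseteq D_i$, then
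$\cb(D\cup\{y_i\})\subseteq\acl(\cb(D)\cup b_i)$.
\end{enumerate}
In particular $\cb(D_{i+1})\subseteq A_{i+1}^\eq$, and the induction continues. The union of
the $D_i$ is $W^\eq$ for a model $W$ of power $\mu$ with $P(W)=A$.

Put $b(y)=\{y\}$ for $y\in A^\eq$, and $b(y)=\emptyset$ for the other $y\in Y$. Any remaining
element is $y_i$ for some least $i$. Let $J(i)$ be the smallest set of indices which contains
$i$ and, whenever $j\in J(i)$ and $e\in E_j\setminus(Y\cup A^\eq)$, contains the least $j'$ with
$e=y_{j'}$. This set is countable. Put
\[
b(y_i)=\bigcup_{j\in J(i)}\bigl(b_j\cup(E_j\cap A^\eq)\bigr).
\]
Given $y$ and $z$, let $b=b(y)\cup b(z)$, and let $J$ be the union of the (at most two) sets
$J(i)$ attached to them. By induction on $j\in J$,
\[
\cb\bigl(Y\cup\{y_{j'}:j'\in J,\ j'\le j\}\bigr)\subseteq\acl(\cb(Y)\cup b).
\]
For the induction step apply $(*)_2$ and Fact \ref{se}(1) to
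$D=Y\cup\{y_{j'}:j'\in J,\ j'<j\}\cup(E_j\cap A^\eq)$. One more application of Fact
\ref{se}(1), in case $y$ or $z$ lies in $A^\eq$, gives the conclusion.
\end{PROOF}

\begin{theorem}\label{tree}
Suppose that $T$ has trees and no escaping type, and $\mu\ge2^{\aleph_1}$. Then there are
$A\prec P$ of power $\mu$ and models $W_S$ $(S\subseteq\mu)$ of power $\mu$ with $P$-part $A$,
pairwise non-isomorphic over $A$.
\end{theorem}

\begin{PROOF}{\ref{tree}}
Take $X_\alpha$ $(\alpha<\mu)$ from Lemma \ref{copies}, and let
$Y_S=\bigcup_{\alpha\in S}X_\alpha$. Each tree has power at most $2^{\aleph_1}$. So Lemma
\ref{support} applies to $X=Y_\mu$ and gives $A$. Let $W_S$ be the model which it supplies
for $Y_S$.

Suppose that $\alpha\in S'\setminus S$ and that $f\colon W_{S'}\to W_S$ is an isomorphism over
$A$. Write $m_s$, $c_t$ and $a_s$ for the elements and labels of $X_\alpha$, and $b(\cdot)$ for
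the supports in $W_S$. We define a branch $t\in{}^{\omega_1}\omega_1$ by induction. Given
$t\rest i$, let
\[
B_i=\cb(Y_S)\cup\bigcup_{j\le i}b\bigl(f(m_{t\rest j})\bigr)\cup\{a_{t\rest(j+1)}:j<i\}.
\]
This is $\cb(Y_S)$ together with a countable set, and $\alpha\notin S$. So by Lemma
\ref{copies} we can choose $t(i)$ with $a_{t\rest(i+1)}\notin\acl(B_i)$.

The element $c_t$ belongs to $W_{S'}^\eq$, and $f$ fixes the labels. Hence for every
$i<\omega_1$
\[
a_{t\rest(i+1)}=d\bigl(f(c_t),f(m_{t\rest i})\bigr)\in\acl\bigl(B_i\cup b(f(c_t))\bigr).
\]
Since $b(f(c_t))$ is countable, this contradicts Lemma \ref{jump}.
\end{PROOF}

This completes the proof of Theorem \ref{main}. Read contrapositively, it shows that a
bound on the number of models in one cardinal gives existence in all cardinals.

\begin{corollary}\label{few}
Suppose that for some $\mu\ge2^{\aleph_1}$, every model of $T^P$ of power $\mu$ is the $P$-part
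of fewer than $2^\mu$ models of $T$ of power $\mu$, up to isomorphism over it. Then every model
of $T^P$, of any cardinality, is the $P$-part of a model of $T$.
\end{corollary}

\begin{PROOF}{\ref{few}}
Clause (B) of Theorem \ref{main} fails, so clause (A) holds.
\end{PROOF}

\end{document}
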